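# Exact formulas for sums of squares of linear forms, triple products of Siegel Eisenstein series, and periods of orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we determine, in every degree $n$ and every weight $k\ge 5n+22$, exactly which Siegel modular forms are polynomials in Siegel Eisenstein series. They include all forms of prime power level. We prove that every such form is a linear combination of products of *three* Eisenstein series, and that two factors do not suffice in any degree $n\ge2$. As a consequence, for every even $s\ge 10n+46$, the number of representations of an $n$-ary quadratic form as a sum of $s$ squares has an exact formula without cusp forms. The same holds for representations by any positive definite integral form in $s$ variables. The proof depends on Poincaré series, genera of pairs of quadratic forms, and a nonvanishing theorem for periods of automorphic forms on definite orthogonal groups.

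## 1. Introduction

In this paper we carry the search for exact sums of squares formulas without cusp forms from integers to quadratic forms in any number of variables. For a symmetric $n\times n$ matrix $T$, put
$$r_s(T):=\#\{X\in\mathbb Z^{s\times n}:\ X^tX=T\}.\tag{1.1}$$
This counts the ways of writing the form $T$ as a sum of $s$ squares of integral linear forms, a problem raised by Mordell [16]. The case $n=1$ is the classical $s$ squares problem.

For $n=1$ and $s=2,4,6,8$, Jacobi [9] wrote the generating function of (1.1) in terms of Lambert series, that is, as an Eisenstein series. For larger $s$ cusp forms appear. Milne [15] removed them for $s=4m^2$ and $s=4m(m+1)$ by means of $m\times m$ Hankel determinants of Lambert series, and proved the companion conjectures of Kac and Wakimoto [10]. See also Zagier [24] and Ono [18].

Milne measures the depth of such a formula by the number of Lambert series in each term. Powers of Jacobi's identities use a number proportional to $s$, while his determinants use about $\sqrt s/2$. Formulas with two factors were later conjectured by Chan and Chua [3], and such formulas were obtained for $8\mid s$ by Imamoḡlu and Kohnen [8].

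These results belong to a line of work on products of Eisenstein series due to Rankin [19], Kohnen and Zagier [13], Borisov and Gunnells [2], Raum [20], and Dickson and Neururer [4]. An elementary treatment of level one appears in [1]. The general result in degree one is the following theorem from [21].

**Theorem 1.1 (Raum and Xia).** *Let $a,b\ge1$ and $a+b\ge3$. Every elliptic modular form of weight $a+b$ on a congruence subgroup is a linear combination of products of two Eisenstein series, of weights $a$ and $b$ and suitable levels.*

For $n\ge2$, Siegel's theorem [22] evaluates the average of (1.1) over a genus. This gives $r_s(T)$ itself when $s\le8$, where the genus has one class. Siegel [23] also showed that Eisenstein series generate the field of modular functions of level one, and Igusa [7] that they generate the ring of even weight forms of degree two and level one. We know of no earlier analog of Theorem 1.1 in higher degree. We will see that its direct analog is false, and we determine what replaces it.

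Let $\Gamma_n:=\mathrm{Sp}_{2n}(\mathbb Z)$, with principal congruence subgroups $\Gamma(N)$. For $\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ put
$$J(\gamma,Z):=\det(CZ+D),\qquad (F|\gamma)(Z):=J(\gamma,Z)^{-k}F(\gamma Z).$$
Let $\mathcal M_k(N)$ be the space of modular forms of weight $k$ on $\Gamma(N)$, and let $\Phi$ be Siegel's operator, which lowers the degree by one. Write $m(U):=\mathrm{diag}(U,(U^t)^{-1})$.

**Definition 1.2 (Eisenstein series).** Let $P^+\subset\Gamma_n$ be the subgroup with $C=0$ and $\det D=1$. We identify $\ell\in P^+\backslash\Gamma_n$ with the oriented lattice spanned by the rows of $(C\ D)$. For an integer $a>n+1$, let $\mathcal E_a$ be the space of the absolutely convergent series
$$\sum_{\ell\in P^+\backslash\Gamma_n}\varphi(\ell)\,J(\ell,Z)^{-a},\tag{1.2}$$
where $\varphi$ is invariant under some $\Gamma(N)$. A product of such spaces means the linear span of the products.

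**Definition 1.3 (Admissible forms).** Let $M\ge3$. A *sign* modulo $M$ is a residue $\epsilon$ congruent to $\pm1$ modulo each prime power dividing $M$.

If $n$ is even, choose $U_\epsilon\in\mathrm{SL}_n(\mathbb Z)$ with $U_\epsilon\equiv\epsilon1_n\pmod M$. We call $F\in\mathcal M_k(M)$ *admissible* if $F|m(U_\epsilon)=F$ for every sign $\epsilon$.

If $n$ is odd, put $U_\epsilon:=\mathrm{diag}(U'_\epsilon,1)$, with $U'_\epsilon$ the matrix chosen in degree $n-1$. We call $F$ *admissible* if $\Phi(F|\delta)$ is admissible for every $\delta\in\Gamma_n$.

Every form of prime power level is admissible. So is every cusp form of odd degree, and every form of even degree on $\Gamma_0(M)$ with a character $\chi(\det D)$. Our main result is

**Theorem 1.4.** *Let $n\ge1$ and $M\ge3$. Let $b$ be the least multiple of $4$ greater than $n+1$, and let $k\ge4b+n+2$ (for example, $k\ge5n+22$). For $F\in\mathcal M_k(M)$ the following are equivalent.*

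(i) *$F$ is a linear combination of products of Eisenstein series of total weight $k$.*

(ii) *$F$ is admissible.*

(iii) *$F\in\mathcal E_{k-2b}\,\mathcal E_b\,\mathcal E_b$.*

The number three cannot be lowered.

**Theorem 1.5.** *Let $n\ge2$ and $k\ge\max(38,4b+n+2)$. Then $\mathcal M_k(4)$ is not contained in $\mathcal E_k+\sum_a\mathcal E_a\mathcal E_{k-a}$.*

For theta series, Theorem 1.4 yields

**Theorem 1.6.** *Let $Q$ be a positive definite integral quadratic form in an even number $s\ge10n+46$ of variables ($s\ge40$ suffices if $n=2$). Let $r_Q(T)$ be the number of representations of the $n$-ary form $T$ by $Q$. There are finitely many Eisenstein series of degree $n$, with Fourier coefficients $\alpha_j,\beta_j,\gamma_j$, such that for all $T$,*
$$r_Q(T)=\sum_j\ \sum_{T_1+T_2+T_3=T}\alpha_j(T_1)\,\beta_j(T_2)\,\gamma_j(T_3).\tag{1.3}$$
*The $T_i$ are positive semidefinite with bounded denominators, so the sum is finite. In particular, (1.3) holds for $r_s(T)$.*

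Unlike Milne's identities, (1.3) is an existence statement. We give neither closed forms for the constants nor a bound for the auxiliary level. We also do not claim that the bound on $k$ is optimal, or that $r_s(T)$ itself requires three factors.

We now describe the ingredients. As in Rankin's method, multiplication by one Eisenstein series followed by a trace produces a Poincaré series. As in [20], we keep the weights fixed and let the level grow. The other two factors then isolate a single genus of *pairs* of quadratic forms. The essential step is to separate the classes of one form by means of such genera. This is Theorem 3.1, a statement about orthogonal groups, whose proof uses strong approximation and the Howe–Moore theorem. No $L$-functions of cusp forms are needed.

Section 2 contains the analytic preliminaries, and Section 3 proves the theorem on orthogonal groups. In Section 4 we write symmetrized Poincaré series as sums of triple products. Sections 5, 6, and 7 prove Theorems 1.4, 1.5, and 1.6, respectively.

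## 2. Eisenstein series and Poincaré series

In this section we collect the estimates and boundary values we need. The arguments adapt classical ones from [12] and [14]. In Sections 2, 4, and 5 the integers $n,b,k,M$ are as in Theorem 1.4.

Let $\Lambda$ be the lattice of half-integral symmetric $n\times n$ matrices. Put
$$S[U]:=U^tSU,\qquad e_S(Z):=e^{2\pi i\,\mathrm{tr}(SZ)},$$
so that $e_S|m(U)=\det(U)^ke_{S[U]}$ for $U\in\mathrm{GL}_n(\mathbb Z)$. Let $G(N)$ be the principal congruence subgroup of $\mathrm{GL}_n(\mathbb Z)$, and let $P(N)\subset\Gamma(N)$ be the subgroup with $C=0$.

Let $I_r\subset\mathbb Z^{2n}$ be spanned by the last $n-r$ basis vectors, and let $\Pi_r\subset\Gamma_n$ be its stabilizer. We compute $\Phi^{n-r}$ by letting $\lambda\to\infty$ in $Z_\lambda:=\mathrm{diag}(Z_1,i\lambda1_{n-r})$. A *strip* is a set of points $Z=X+iY$ with $X$ bounded and $Y\ge c1_n$, where $c>0$.

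**Lemma 2.1.** *Uniformly for $\gamma\in\Gamma_n$ and $Z$ in a strip,*
$$|J(\gamma,Z)|\gg|J(\gamma,i1_n)|\ge1,$$
*and each leading principal minor of $\mathrm{Im}(\gamma Z)$ is $\gg|J(\gamma,Z)|^{-2}$. Moreover, $|J(\ell,Z_\lambda)|\to\infty$ unless $\ell\supset I_r$.*

*Proof.* The matrix $\mathrm{Im}(\gamma Z)^{-1}$ has determinant $|J(\gamma,Z)|^2/\det Y$. It is the Gram matrix of the rows $(c,d)$ of $(C\ D)$ for the form
$$cYc^t+(cX+d)Y^{-1}(cX+d)^t\ \gg\ cYc^t+dY^{-1}d^t.\tag{2.1}$$
Any product of distinct diagonal entries in a diagonalization of $\mathrm{diag}(Y,Y^{-1})$ is $\gg1/\det Y$. By the Cauchy–Binet formula, the Gram determinant of any set of the rows is therefore $\gg1/\det Y$ times their Euclidean Gram determinant, which is a positive integer. Taking all the rows gives the first assertion. Jacobi's formula for complementary minors gives the second.

At $Z_\lambda$, the same expansion shows that $|J|\to\infty$ unless every nonzero maximal minor of $(C\ D)$ uses all of the last $n-r$ columns. That condition says $\ell\supset I_r$. ∎

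**Lemma 2.2.** *The space $\mathcal E_a$ is stable under $\Gamma_n$, and under $Z\mapsto(Z+B)/d$ for rational symmetric $B$ and positive integers $d$. The operator $\Phi$ maps $\mathcal E_a$ into the corresponding space of degree $n-1$.*

*Proof.* Stability under $\Gamma_n$ is clear. Let $\alpha=\left(\begin{smallmatrix}1&B\\0&d\end{smallmatrix}\right)$, and let $\ell'$ be the primitive oriented lattice in the rational span of $\ell\alpha$. Then $\ell\mapsto\ell'$ is a bijection, and $J(\ell,\alpha Z)=c(\ell)J(\ell',Z)$ with $c(\ell)>0$.

If $\gamma$ lies in a small enough principal congruence subgroup, then $\gamma_1=\alpha\gamma\alpha^{-1}\in\Gamma(N)$. In that case $(\ell\gamma_1)'=\ell'\gamma$ and $c(\ell\gamma_1)=c(\ell)$. The substituted series thus has the form (1.2).

By Lemma 2.1 we may apply $\Phi$ termwise. This leaves the sum over $\ell\supset I_{n-1}$, which is a series (1.2) of degree $n-1$. ∎

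We use Siegel's theorem [22], [11] in the following form. The level one Eisenstein series
$$E_b=\sum_{T\in\Lambda,\ T\ge0}A(T)\,e_T,\qquad A(0)=1,\tag{2.2}$$
is an average, with positive weights, of the theta series of the even unimodular lattices of rank $2b$. Every $A(T)$ is positive. Also $A(T)=A(T')$ whenever $T'=T[U]$ with $U\in\mathrm{GL}_n(\widehat{\mathbb Z})$.

Call a Fourier series $g$ *dominated* if, for some $d$, its coefficients are bounded by a constant multiple of those of $E_b(Z/d)^2$. If $g$ is dominated and $P(M)$-invariant, put
$$\mathcal P(g):=\sum_{\gamma\in P(M)\backslash\Gamma(M)}J(\gamma,Z)^{-k}g(\gamma Z).\tag{2.3}$$

**Lemma 2.3.** *If $g$ is dominated, then $|g(\gamma Z)|\ll|J(\gamma,Z)|^{4b}$ for $\gamma\in\Gamma_n$ and $Z$ in a strip. The constant depends only on the strip and the dominating series. Hence (2.3) and its $\Gamma_n$-translates converge absolutely and uniformly in strips, and $\mathcal P(g)\in\mathcal M_k(M)$.*

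*Proof.* Put $Y'=\mathrm{Im}(\gamma Z)$. Then $|g(\gamma Z)|\ll E_b(iY'/d)^2$. Replacing $\gamma$ by some $m(U)\gamma$, we may assume that the Gram–Schmidt norms of $Y'$ satisfy $y_j\le\frac43y_{j+1}$.

By Poisson summation, a shifted Gaussian sum over a lattice is at most the unshifted one. Summing each theta series in (2.2) one vector at a time gives
$$E_b(iY'/d)\ll\prod_j(1+y_j^{-1})^b\ll(y_1\cdots y_h)^{-b},$$
where $h$ is the last index with $y_h<1$, or $h=0$ if there is none. The product $y_1\cdots y_h$ is a leading minor of $Y'$. Now use Lemma 2.1 and $k-4b>n+1$. ∎

For positive semidefinite $S\in M^{-1}\Lambda$, define
$$g_S:=\sum_{S'\in S[G(M)]}e_{S'},\qquad P_S:=\mathcal P(g_S).\tag{2.4}$$
The series $g_S$ is dominated because $A(MS)>0$. We have $P_S|m(U)=P_{S[U]}$ for $U\in\mathrm{SL}_n(\mathbb Z)$.

**Lemma 2.4.** *Let $S=\mathrm{diag}(S_0,0)$, with $S_0$ positive definite of size $r$, and let $\delta\in\Gamma_n$. Then:*

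(a) *$\Phi^{n-j}(P_S|\delta)=0$ for $j<r$.*

(b) *$\Phi^{n-r}(P_S|\delta)=0$ unless $\delta\in\Gamma(M)\Pi_r$.*

(c) *As $S_0$ varies, the forms $\Phi^{n-r}P_S$ span the cusp forms of degree $r$, weight $k$, and level $M$ (the constants if $r=0$).*

*Proof.* By Lemma 2.3 we may apply $\Phi^{n-j}$ to each term $g_S|\gamma$ of $P_S|\delta$. By Lemma 2.1 the limit is zero unless $\gamma=p\gamma'$, where $p$ has $C=0$ and $\gamma'$ lies in the embedded $\Gamma_j$. In that case the limit keeps those terms of the Fourier series $g_S|p$ whose exponent has the form $\mathrm{diag}(*,0_{n-j})$. There are none if $j<r$. If $j=r$, the term $e_S|p$ survives exactly when $p\in\Pi_r$.

Let $\Gamma_S\subset P(M)$ be the stabilizer of $e_S$. It follows that $\Phi^{n-r}(P_S|\delta)$ is the sum of $e_S|\gamma$ over $\gamma\in\Gamma_S\backslash(\Gamma(M)\delta\cap\Pi_r)$. This proves (a) and (b).

The natural map from $\Gamma(M)\cap\Pi_r$ to the level $M$ subgroup of $\Gamma_r$ is onto, and $\Gamma_S$ is the inverse image of $\Gamma_{S_0}$. The map preserves $J$, since $M\ge3$. Hence $\Phi^{n-r}P_S$ is the Poincaré series $P_{S_0}$ of degree $r$, which is cuspidal by (a).

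Since $k>2r$, unfolding shows that the Petersson product of a cusp form with $P_{S_0}$ is a nonzero multiple of its $S_0$-th coefficient. This proves (c). ∎

## 3. Periods of definite orthogonal groups

In this section we prove the theorem that separates the classes in a genus. Let $V$ be a positive definite quadratic space of dimension $r\ge1$ over $\mathbb Q$, let $O$ be its orthogonal group, and let $\mathbb A$ be the ring of *finite* adeles. The space $O(\mathbb Q)\backslash O(\mathbb A)$ is compact. We denote right translation by $\pi$.

Call $\beta\in\mathrm{End}(V)$ *regular* if it is self-adjoint and has $r$ distinct eigenvalues. Its centralizer $H_\beta$ in $O$ consists of the square roots of $1$ in the algebra generated by $\beta$. Thus $H_\beta(\mathbb A)=\prod_pH_\beta(\mathbb Q_p)$ is a compact abelian group. It contains the group $\mu:=\prod_p\{\pm1\}$ of scalars.

**Theorem 3.1.** *Let $f$ be a locally constant, $\mu$-invariant function on $O(\mathbb Q)\backslash O(\mathbb A)$. Suppose that*
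$$\int_{H_\beta(\mathbb A)}f(hg)\,dh=0\tag{3.1}$$
*for every regular $\beta$ and every $g\in O(\mathbb A)$. Then $f=0$.*

Let $\mathcal F$ be the space of all such $f$. It is stable under $\pi$. Let $O^1$ denote the kernel of the spinor norm on $SO$. Then $O^1(\mathbb A)$ is normal in $O(\mathbb A)$, with abelian quotient. For $r\ge3$ we use the following known results.

(A) The spinor norm maps $SO(\mathbb Q_p)$ onto all square classes, and $SO(\mathbb Q)$ onto the positive ones. For almost all $p$ it maps the rotations of a given lattice onto the unit classes [17, 91:6, 101:8, 92:5].

(B) If $V_p$ is isotropic, then $O^1(\mathbb Q)O^1(\mathbb Q_p)$ is dense in $O^1(\mathbb A)$. This is strong approximation [17, 104:4].

(C) Let $V_p$ be isotropic. In a unitary representation of $\mathrm{Spin}(V_p)$ without nonzero fixed vectors, matrix coefficients tend to zero along any sequence which tends to infinity in every almost simple factor. This is the Howe–Moore theorem [6]. There are two factors only if $r=4$.

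We begin with planes.

**Lemma 3.2.** *Let $W=\mathbb Q^2$ carry the positive definite form $d_1x_1^2+d_2x_2^2$. Let $\Sigma$ be a finite set of primes containing $2$, outside of which $d_1$ and $d_2$ are units. There is a regular $\beta$ on $W$ such that $H_\beta(\mathbb Q_p)=\{\pm1\}$ for $p\in\Sigma$, and $H_\beta(\mathbb Q_p)$ preserves $\mathbb Z_p^2$ for $p\notin\Sigma$.*

*Proof.* Let $E=\mathbb Q(\sqrt{-d_1d_2})$. The norms from $E\otimes\mathbb Q_p$ have index at most $2$ in $\mathbb Q_p^\times$, while the squares have index at least $4$. So some local norm is a nonsquare.

Every ray class of $E$ contains infinitely many primes of degree one. Hence there is $z=x+y\sqrt{-d_1d_2}$ whose norm $\Delta$ is a nonsquare at each $p\in\Sigma$, and whose divisor outside $\Sigma$ is one prime of degree one. Put
$$\beta=\begin{pmatrix}x&d_2y\\d_1y&-x\end{pmatrix}.$$
Then $\beta$ is self-adjoint, is integral outside $\Sigma$, and satisfies $\beta^2=\Delta$.

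If $\Delta$ is a nonsquare in $\mathbb Q_p$, then $H_\beta(\mathbb Q_p)=\{\pm1\}$. Otherwise $p\notin\Sigma$ and $\Delta$ is a unit, so the further elements $\pm\beta/\sqrt\Delta$ are integral. ∎

A *splitting* is a rational orthogonal decomposition $V=V_1\perp\dots\perp V_m$ into planes and lines. Its *sign group* $\Xi\subset O(\mathbb Q)$ consists of the maps equal to $\pm1$ on each $V_i$. Put $\Xi(\mathbb A):=\prod_p\Xi$.

**Lemma 3.3.** *If $f\in\mathcal F$ is right invariant under $\Xi(\mathbb A)$ for some splitting, then $f=0$.*

*Proof.* We first show that $f$ vanishes on $O(\mathbb Q_q)$ for every prime $q$.

Let $L$ be the lattice spanned by an orthogonal basis adapted to the splitting. Choose a finite set $\Sigma\ni2,q$ outside of which $L_p$ is unimodular and $f$ is invariant under $O(L_p)$. Apply Lemma 3.2 to each plane. Take the direct sum of the resulting operators, adding rational scalars on the $V_i$ to make all eigenvalues distinct. This gives a regular $\beta$ with
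$$H_\beta(\mathbb Q_p)=\Xi\quad(p\in\Sigma),\qquad H_\beta(\mathbb Q_p)\subset O(L_p)\quad(p\notin\Sigma).$$

Let $g\in O(\mathbb Q_q)$. For $\xi\in\Xi$, write $\xi=\xi_q\xi^q$, where $\xi_q$ is the component at $q$. The components of $h$ away from $q$ commute with $g$ and fix $f$. So (3.1) says that $\sum_\xi f(\xi_qg)=0$. Since $\xi$ is rational,
$$f(\xi_qg)=f(\xi\,\xi_qg)=f(g\,\xi^q)=f(g).\tag{3.2}$$
Hence $f(g)=0$.

The same conclusion holds for $\pi(c)f$ whenever $c\in O(\mathbb A)$ commutes with $\Xi$. If $r\le2$, we may use the splitting with one summand. Every $c$ is then allowed, and the lemma follows.

Let $r\ge3$ and $x\in O(\mathbb A)$. Write $x=x'c$ with $x'\in SO(\mathbb A)$ and $c\in O(V_1)(\mathbb A)$. Let $K\subset SO(\mathbb A)$ be a compact open subgroup fixing $f':=\pi(c)f$.

By (A), the quotient of $\mathbb A^\times$ by $\mathbb Q_{>0}$, the squares, and the spinor norms of $K$ is a finite quotient of $\widehat{\mathbb Z}^\times$. By Dirichlet's theorem, each of its classes meets $\mathbb Q_q^\times$ for infinitely many $q$. Using (A) again, we can write
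$$x'=\gamma ygu,\qquad\gamma\in SO(\mathbb Q),\quad y\in O^1(\mathbb A),\quad g\in SO(\mathbb Q_q),\quad u\in K,$$
with $V_q$ isotropic. By (B), $f(x)=f'(yg)$ is a value of $f'$ on $O(\mathbb Q_q)$. It is therefore zero. ∎

**Lemma 3.4.** *Let $r\ge3$, let $V_p$ be isotropic, and let $\Xi$ be a sign group. Let $\pi$ be a unitary representation of $O(\mathbb Q_p)$, trivial on $-1$, with no nonzero $O^1(\mathbb Q_p)$-fixed vector. For each $v\ne0$ there is $g\in O^1(\mathbb Q_p)$ with $\sum_{\xi\in\Xi}\pi(\xi g)v\ne0$.*

*Proof.* Let $\xi\ne\pm1$ have eigenspaces $V^\pm$, and let $\mathfrak a$ be a simple ideal of $\mathfrak{so}(V_p)$. We claim that the $\mathfrak a$-component of $\mathrm{Ad}(\xi)-1$ is not identically zero.

Otherwise $\mathrm{Ad}(\xi)$ would preserve the complementary ideal, hence also $\mathfrak a$, and would fix $\mathfrak a$ pointwise. Any $x\in\mathfrak a$ would then equal $x^++x^-$ with $x^\pm\in\mathfrak{so}(V^\pm)$. Its bracket with the $(-1)$-eigenspace $V^+\otimes V^-$ of $\mathrm{Ad}(\xi)$ would lie both in that eigenspace and in $\mathfrak a$, and so vanish. Thus $x^+\otimes1+1\otimes x^-=0$. The skew maps $x^\pm$ would be scalars, so $x=0$. This proves the claim.

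Take a nilpotent element with a nonzero component in each simple ideal. Its conjugates under $\mathrm{Spin}(V_p)$ span the Lie algebra. Also, $\mathrm{Spin}(V_p)$ is Zariski dense in a connected group. Therefore some conjugate $X$ has the following property: for every $\xi\ne\pm1$, the element $\mathrm{Ad}(\xi)X-X$ has a nonzero component in every simple ideal.

Put $g_t=\exp(tX)$. For $\xi\ne\pm1$, the element
$$g_t^{-1}\xi g_t\xi^{-1}=\exp(-tX)\exp(t\,\mathrm{Ad}(\xi)X)$$
is a nonconstant polynomial function of $t$ in each almost simple factor. So it tends to infinity in each factor as $|t|_p\to\infty$. By (C),
$$\Big\langle\sum_\xi\pi(\xi g_t)v,\ \pi(g_t)v\Big\rangle=\sum_\xi\langle\pi(g_t^{-1}\xi g_t)v,v\rangle\longrightarrow2\|v\|^2.\qquad∎$$

*Proof of Theorem 3.1.* If $r\le2$, apply Lemma 3.3 to the splitting with one summand. Let $r\ge3$ and suppose $\mathcal F\ne0$. In each of two cases we contradict Lemma 3.3.

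*Case 1: $\mathcal F$ contains a nonzero $O^1(\mathbb A)$-invariant function.*

For a suitable compact open $K$, the functions in $\mathcal F$ fixed by $O^1(\mathbb A)K$ form a nonzero finite-dimensional space. The group $O(\mathbb A)$ acts on it through an abelian quotient. So $\mathcal F$ contains a character $\omega$, trivial on $O(\mathbb Q)$, $O^1(\mathbb A)$, and $\mu$.

By (A), the restriction of $\omega$ to $SO(\mathbb A)$ is the spinor norm composed with a character $\chi$ of $\mathbb A^\times/\mathbb Q_{>0}$ of order at most $2$. Let $E$ be the corresponding quadratic étale algebra. Each $\chi_p$ is trivial on the norms from $E$.

We claim that every ternary subspace $W\subset V$ contains a plane whose determinant is a norm from $E$. The space $W_p$ represents every square class except possibly $-\det W$, and there is an exception for only finitely many $p$. The local norms contain at least two square classes. By weak approximation there is $z\in E^\times$ with $Nz>0$ and with $-Nz$ a nonsquare at each exceptional $p$. By the Hasse–Minkowski theorem, $W$ contains a vector of norm $Nz\cdot\det W$. Its orthogonal complement in $W$ is the required plane.

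Split off such planes until the remaining dimension is at most $2$. The resulting sign group is generated by $-1$ and by the maps equal to $-1$ on one of these planes and to $1$ on its complement. The spinor norm of such a map is the determinant of the plane. Hence $\omega$ is trivial on $\Xi(\mathbb A)$, contrary to Lemma 3.3.

*Case 2: $\mathcal F$ contains no such function.*

Let $V_p$ be isotropic. We first check that the closure of $\mathcal F$ in $L^2$ has no nonzero $O^1(\mathbb Q_p)$-fixed vector. The projection onto these vectors commutes with $O(\mathbb A)$. It therefore preserves each finite-dimensional space $\mathcal F^K$. By (B) and normality, a function in $\mathcal F$ fixed by $O^1(\mathbb Q_p)$ is fixed by $O^1(\mathbb A)$, and so is zero. Thus the projection vanishes, and Lemma 3.4 applies at $p$.

Take $0\ne f\in\mathcal F$. There are only finitely many $p$ with $V_p$ anisotropic, and there are none unless $r=3$ or $4$. At such a prime choose an orthogonal basis, and let $\eta_1,\eta_2,\eta_3$ each change the signs of two of the first three basis vectors. Since $\eta_1\eta_2=\eta_3$, the three functions $f+\pi(\eta_i)f$ cannot all vanish. Replace $f$ by a nonzero one, and do this at each anisotropic prime in turn.

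For a plane $W$, let $\eta_W$ be $-1$ on $W$ and $1$ on $W^\perp$. Now $f$ is fixed at each anisotropic $p$ by some $\eta_{W_p}$. Choose a rational plane $W$ close to all the $W_p$. Since $f$ has an open stabilizer, it is fixed by $\eta_W$ at these primes. Take the splitting $W\perp W^\perp$, or any splitting if there are no anisotropic primes.

The function $f$ is fixed by $\Xi$ at all primes except finitely many isotropic ones. At each of those, Lemma 3.4 lets us replace $f$ by a nonzero function $\sum_\xi\pi(\xi_pg)f\in\mathcal F$. This gains invariance at $p$ and keeps it at the other primes. We arrive at a nonzero $\Xi(\mathbb A)$-invariant element of $\mathcal F$, contrary to Lemma 3.3. ∎

## 4. Pairs of quadratic forms and triple products

In this section we show that symmetrized Poincaré series belong to
$$\mathcal T:=\mathcal M_k(M)\cap\mathcal E_{k-2b}\mathcal E_b\mathcal E_b.$$
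Put $\widehat G:=\{U\in\mathrm{GL}_n(\widehat{\mathbb Z}):U\equiv1\pmod M\}$.

**Lemma 4.1.** *Let $T_1,T_2$ be rational and positive semidefinite, with $T_1+T_2\in M^{-1}\Lambda$. Let $\Omega$ be the set of pairs of rational positive semidefinite matrices of the form $(T_1[U],T_2[U])$ with $U\in\widehat G$. Then*
$$g_\Omega:=\sum_{(T_1',T_2')\in\Omega}e_{T_1'+T_2'}$$
*is dominated and $P(M)$-invariant, and $\mathcal P(g_\Omega)\in\mathcal T$.*

*Proof.* Choose $d$ with $dT_1,dT_2\in\Lambda$. Let $\Omega_N$ be the set of positive semidefinite pairs in $(d^{-1}\Lambda)^2$ which are congruent modulo $N\Lambda\otimes\widehat{\mathbb Z}$ to some $(T_1[U],T_2[U])$ with $U\in\widehat G$. Put
$$h_N:=\sum_{(T_1',T_2')\in\Omega_N}A(dT_1')A(dT_2')\,e_{T_1'+T_2'}.\tag{4.1}$$

The part of $E_b(Z/d)$ supported on one residue class modulo $N\Lambda$ is a linear combination of rational translates of $E_b(Z/d)$. By Lemma 2.2, $h_N\in\mathcal E_b\mathcal E_b$. The exponents in (4.1) lie in $M^{-1}\Lambda$, and $\Omega_N$ is stable under $G(M)$. So $h_N$ is $P(M)$-invariant.

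Choose a multiple $N'$ of $M$ with $h_N\in\mathcal M_{2b}(N')$, and let
$$E:=\sum_{\gamma\in P(N')\backslash\Gamma(N')}J(\gamma,Z)^{2b-k}\in\mathcal E_{k-2b}.$$
Unfolding gives
$$\sum_{\delta\in\Gamma(N')\backslash\Gamma(M)}(E\,h_N)|\delta=[P(M):P(N')]\ \mathcal P(h_N).\tag{4.2}$$
Hence $\mathcal P(h_N)\in\mathcal T$.

Let $N$ run through the factorials. Since $\widehat G$ is compact, the sets $\Omega_N$ decrease to $\Omega$. On $\Omega$ the coefficient in (4.1) is the positive constant $A(dT_1)A(dT_2)$. All the $h_N$ are dominated by $E_b(Z/d)^2$. By Lemma 2.3 and dominated convergence, $\mathcal P(h_N)$ tends pointwise to a positive multiple of $\mathcal P(g_\Omega)$. The space $\mathcal T$ is finite-dimensional, so it contains this limit. ∎

**Theorem 4.2.** *Let $S=\mathrm{diag}(S_0,0)\in M^{-1}\Lambda$, with $S_0$ positive definite of size $r$. If $r<n$ or $n$ is even, then*
$$\sum_\epsilon P_S|m(U_\epsilon)\in\mathcal T,\tag{4.3}$$
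*where $\epsilon$ runs over the signs modulo $M$. If $r=n$ is odd, then $P_S\in\mathcal T$.*

*Proof.* For $r=0$, apply Lemma 4.1 with $T_1=T_2=0$. Let $r\ge1$, let $V=\mathbb Q^r$ carry the form $S_0$, and use the notation of Section 3. Fix a linear functional $\lambda$ on $\mathcal M_k(M)$ which vanishes on $\mathcal T$.

*We first attach to $\lambda$ a function on $O(\mathbb A)$.* Put $R_0=(1_r\ \ 0)$. The set $R_0\widehat G$ consists of the surjections $\widehat{\mathbb Z}^n\to\widehat{\mathbb Z}^r$ congruent to $R_0$ modulo $M$. Let $K$ be the group of elements of $O(\mathbb A)\cap\mathrm{GL}_r(\widehat{\mathbb Z})$ congruent to $1$ modulo $M$. For $g\in O(\mathbb A)$, let $\mathcal R(g)$ be the set of rational matrices in $gR_0\widehat G$.

This set is empty or is one $G(M)$-orbit. Indeed, two of its members map $\mathbb Z^n$ onto the same lattice $L$ and agree modulo $ML$. Choose bases so that the first is $R_0$. If $r=n$ there is nothing more to prove. If $r<n$, write the second as $R_0U_1$ with $U_1\in\mathrm{SL}_n(\mathbb Z)$. Lift $U_1\bmod M$ to $U_2\in\mathrm{SL}_n(\mathbb Z)$ with $R_0U_2=R_0$. Then $U_2^{-1}U_1\in G(M)$ carries the first member to the second.

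For $R\in\mathcal R(g)$ we have $S_0[R]\in M^{-1}\Lambda$. Define
$$f_0(g):=\lambda(P_{S_0[R]})\ \text{ for }R\in\mathcal R(g),\qquad f_0(g):=0\ \text{ if }\mathcal R(g)=\emptyset.\tag{4.4}$$
This is a function on $O(\mathbb Q)\backslash O(\mathbb A)/K$.

*We next show that $f_0$ satisfies (3.1).* Let $\beta$ be regular and $H=H_\beta$. An affine change of $\beta$ does not alter $H$, so we may assume its eigenvalues lie in $(0,1)$. Then $S_1:=S_0\beta$ and $S_2:=S_0(1-\beta)$ are positive definite. Their sum is $S_0$, and their common isometry group is $H$.

If every $\mathcal R(hg)$ is empty, then (3.1) is trivial. Otherwise we replace $g$ by some $hg$ and pick $R\in\mathcal R(g)$. Let $\Omega$ be the set which Lemma 4.1 attaches to $(S_1[R],S_2[R])$. We claim that
$$\Omega=\{(S_1[R'],S_2[R']):\ R'\in\mathcal R(hg),\ h\in H(\mathbb A)\}.\tag{4.5}$$

The inclusion $\supset$ is clear. Conversely, let $(T_1',T_2')=(S_1[RU],S_2[RU])\in\Omega$. On $\mathbb Q^n/\ker(T_1'+T_2')$ this pair defines a self-adjoint operator with the same characteristic polynomial as $\beta$. So this space and $V$ are both free modules of rank one over $\mathbb Q[\beta]$, and their forms can be written as $\mathrm{Tr}(\kappa'xy)$ and $\mathrm{Tr}(\kappa xy)$.

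The two pairs are isomorphic over every $\mathbb Q_p$. Thus $\kappa'/\kappa$ is a square at every finite place, and so is a square in $\mathbb Q[\beta]$. Hence $T_i'=S_i[R']$ for a rational matrix $R'$. Since $R'$ and $RU$ give the same pair, $R'=hRU$ with $h\in H(\mathbb A)$. This proves (4.5).

The pair determines $R'$ up to $H(\mathbb Q)$. The $G(M)$-orbits in $\Omega$ therefore correspond to those cosets of
$$H(\mathbb Q)\,\big(H(\mathbb A)\cap gKg^{-1}\big)$$
in $H(\mathbb A)$ on which $\mathcal R(hg)\ne\emptyset$. There are finitely many cosets, all of the same measure.

An element of $G(M)$ which fixes $T_1'+T_2'$ induces an automorphism of a positive definite lattice congruent to $1$ modulo $M$. By Minkowski's lemma this automorphism is trivial, so the element fixes both $T_1'$ and $T_2'$. Each orbit thus contributes exactly $g_{S_0[R']}$ to $g_\Omega$. Consequently $\int f_0(hg)\,dh$ is a constant multiple of $\lambda(\mathcal P(g_\Omega))$, which is zero by Lemma 4.1.

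*We finally apply Theorem 3.1.* Let $f$ be the average of $f_0$ over $\mu$. Since $\mu\subset H_\beta(\mathbb A)$, the function $f$ satisfies (3.1). Hence $f(1)=0$. As $f_0$ is $K$-invariant, this says
$$\sum_\epsilon f_0(\epsilon)=0,\tag{4.6}$$
where the sum is over the signs modulo $M$, each lifted to $\mu$.

If $r<n$ or $n$ is even, then $R_0U_\epsilon\in\mathcal R(\epsilon)$. So (4.6) says that $\lambda$ annihilates the sum in (4.3). If $r=n$ is odd, taking determinants shows that $\mathcal R(\epsilon)$ is empty unless $\epsilon\equiv\pm1\pmod M$. So (4.6) says that $\lambda(P_S)=0$. Since $\lambda$ was arbitrary, the theorem follows. ∎

## 5. The triple product form of Siegel modular forms

In this section we combine Lemma 2.4 and Theorem 4.2 to prove the main result.

*Proof of Theorem 1.4.* It is clear that (iii) implies (i).

Assume (i), with $n$ even. Choose a multiple $N$ of $M$ such that every function $\varphi$ involved is $\Gamma(N)$-invariant. Lift $\epsilon$ to a sign modulo $N$, and choose $U_\epsilon$ for the modulus $N$. Then $m(U_\epsilon)$ lies in $P^+$ and is central modulo $N$. Hence $\varphi(\ell\,m(U_\epsilon))=\varphi(\ell)$, and $F$ is admissible. For odd $n$, apply this to each $\Phi(F|\delta)$, using Lemma 2.2. Thus (i) implies (ii).

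Now let $F$ be admissible, let $0\le r\le n$, and suppose that
$$\Phi^{n-j}(F|\delta)=0\qquad\text{for all }j<r\text{ and all }\delta\in\Gamma_n.\tag{5.1}$$
We construct $G\in\mathcal T$ such that $F-G$ satisfies (5.1) with $r+1$ in place of $r$. Since $F-G$ is again admissible, induction from $r=0$ to $r=n$ then proves (iii).

Let $\delta_i$ represent the cosets in $\Gamma_n/\Gamma(M)\Pi_r$. By (5.1), each $f_i:=\Phi^{n-r}(F|\delta_i)$ is a cusp form. By Lemma 2.4(c), $f_i=\Phi^{n-r}G_i$, where $G_i$ is a linear combination of series $P_S$ with $S=\mathrm{diag}(S_0,0)$ and $S_0$ positive definite of size $r$. By Lemma 2.4(a) and (b), the form
$$F-\sum_iG_i|\delta_i^{-1}\tag{5.2}$$
satisfies (5.1) for $r+1$. If $r=n$ is odd, each $G_i$ lies in $\mathcal T$ by Theorem 4.2, and we are done.

In the remaining cases, admissibility gives
$$\Phi^{n-r}\big(F|\delta_i\,m(U_\epsilon)^{-1}\big)=f_i.$$
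The matrix $m(U_\epsilon)$ is diagonal modulo $M$, so it normalizes $\Gamma(M)\Pi_r$. Thus the $\delta_i\,m(U_\epsilon)^{-1}$ form another system of representatives, with the same cusp forms $f_i$. For each $\epsilon$ we may therefore replace the sum in (5.2) by
$$\sum_iG_i|m(U_\epsilon)\delta_i^{-1}.$$
Let $G$ be the average of these sums over $\epsilon$. By (4.3) and the stability of $\mathcal T$ under $\Gamma_n$, we have $G\in\mathcal T$. ∎

## 6. Products of two Eisenstein series

In this section we exhibit cusp forms of degree two which are orthogonal to every product of two Eisenstein series, whatever their levels.

Let $\nu$ be the nontrivial character of $\Gamma_2$. It is trivial on $\Gamma(2)$ and equals $-1$ on the primitive transvections. We use Igusa's nonzero forms [7]: $\chi_{35}$, of weight $35$ and trivial character, and $\chi_{30}=\chi_{35}/\chi_5$, of weight $30$ and character $\nu$. Here $\chi_5$ is the product of the ten even theta constants. Multiplying by powers of $E_4$ and $E_6$ gives, for each $k\ge38$, a nonzero form
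$$F=\sum_Ta(T)e_T,\qquad F|\gamma=\nu(\gamma)^{k+1}F\quad(\gamma\in\Gamma_2),\tag{6.1}$$
of weight $k$. Put $\sigma=\mathrm{diag}(1,-1)$. Since $\sigma\equiv1\pmod2$,
$$a(T[\sigma])=(-1)^ka(T).\tag{6.2}$$

For odd $k$, the form $F$ is cuspidal because $\chi_{35}$ is. For even $k$, apply (6.1) to the translations by $xx^t$, with $x^t=(1,0),(0,1),(1,1)$. We find that $a(T)\ne0$ forces
$$2T[x]=ux_1^2+vx_1x_2+wx_2^2,\qquad u,v,w\text{ odd}.\tag{6.3}$$
In particular $\det T\ne0$, and $F$ is again cuspidal.

**Lemma 6.1.** *The form $F$ in (6.1) is orthogonal to $\mathcal E_k$ and to every $\mathcal E_a\mathcal E_{k-a}$.*

*Proof.* Put $a'=k-a$, and let $E\in\mathcal E_a$ and $E'\in\mathcal E_{a'}$ have a common even level $N\ge4$. By (6.1) we may assume that $E=\sum_{P(N)\backslash\Gamma(N)}J(\gamma,Z)^{-a}$. The Petersson product unfolds to the absolutely convergent integral
$$\int_{P(N)\backslash\mathbb H_2}F\,\overline{E'}\,\det(Y)^{k-3}\,dX\,dY.\tag{6.4}$$
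Taking $a=k$ and $E'=1$ here gives the assertion for $\mathcal E_k$.

Write $\omega(U):=\nu(m(U))^{k+1}$, which depends only on $U$ modulo $2$. For $U\in\mathrm{SL}_2(\mathbb Z)$, the integral is unchanged when $E'$ is replaced by $\omega(U)E'|m(U)$. After averaging, we may assume that the function $\varphi$ defining $E'$ satisfies $\varphi(\ell\,m(U))=\omega(U)\varphi(\ell)$.

Let $c(T)$ be the Fourier coefficients of $E'$. The terms of (1.2) with $\det C=0$ contribute only to singular $T$. Index the others by $R=C^{-1}D\in\mathrm{Sym}_2(\mathbb Q)$, and let $\psi(R)$ be the sum of $\varphi(\ell)\det(C)^{-a'}$ over the two orientations. The Lipschitz formula [14, §18] gives, for positive definite $T\in N^{-1}\Lambda$,
$$c(T)=\mathrm{const}\cdot\det(T)^{a'-3/2}\sum_{R\in\mathrm{Sym}_2(\mathbb Q/N\mathbb Z)}\psi(R)\,e^{2\pi i\,\mathrm{tr}(TR)}.\tag{6.5}$$

We have $\psi(URU^t)=\omega(U)\psi(R)$ for $U\in\mathrm{SL}_2(\mathbb Z)$. By density the same holds for $U\in\mathrm{SL}_2(\widehat{\mathbb Z})$. Therefore
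$$c(T[U])=\omega(U)\,c(T)\tag{6.6}$$
whenever $U\in\mathrm{SL}_2(\widehat{\mathbb Z})$ and $T[U]$ is rational and positive definite.

Every binary form over $\mathbb Z_p$ has an automorphism $\rho_p$ of determinant $-1$. Put $U=\rho\sigma\in\mathrm{SL}_2(\widehat{\mathbb Z})$, so that $T[U]=T[\sigma]$. If $k$ is odd, then $\omega(U)=1$.

If $k$ is even and $T$ is as in (6.3), take $\rho_2=\left(\begin{smallmatrix}-1&-v/u\\0&1\end{smallmatrix}\right)$. Then $U\equiv\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\pmod2$. Modulo $2$, the matrix $m(U)$ is conjugate to the translation by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, which is a product of three transvections. So $\omega(U)=-1$.

In both cases, (6.2) and (6.6) show that $a(T)\overline{c(T)}$ changes sign under $T\mapsto T[\sigma]$. After integration over $X$, the integral (6.4) is a multiple of
$$\int_{G(N)\backslash\{Y>0\}}\Big(\sum_{T>0}a(T)\overline{c(T)}\,e^{-4\pi\,\mathrm{tr}(TY)}\Big)\det(Y)^{k-3}\,dY.$$
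The map $Y\mapsto Y[\sigma]$ preserves the quotient and the measure, and it changes the sign of the integrand. The integral is therefore zero. ∎

*Proof of Theorem 1.5.* The form $F$ is a cusp form of degree two and level $4$. By Lemma 2.4(c), $F=\Phi^{n-2}\widetilde F$ for some $\widetilde F\in\mathcal M_k(4)$ of degree $n$.

Suppose that $\widetilde F$ lies in $\mathcal E_k+\sum_a\mathcal E_a\mathcal E_{k-a}$. By Lemma 2.2, $F$ lies in the corresponding space of degree two. By Lemma 6.1, $F$ is then orthogonal to itself, which is impossible. ∎

## 7. The sums of squares identities

In this section we apply Theorem 1.4 to theta series. We then show that Eisenstein series of auxiliary level cannot be avoided.

*Proof of Theorem 1.6.* The theta series $\sum_Tr_Q(T)e_T$ has weight $k=s/2$ on some $\Gamma_0(M)$, with a character $\chi(\det D)$ [5]. We may take $M\ge3$.

If $n$ is even, the theta series is admissible, and $4b+n+2\le5n+18$. So Theorem 1.4 applies when $s\ge10n+36$. For $n=2$ we have $b=4$, and $s\ge40$ suffices.

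If $n$ is odd, use the identity in degree $n+1$ and apply $\Phi$. By Lemma 2.2, the result is again a sum of triple products of Eisenstein series.

In each case, comparing the coefficients of $e_T$ yields (1.3). ∎

An odd number of squares reduces to (1.3) through the finite sum
$$r_{s+1}(T)=\sum_{x\in\mathbb Z^n}r_s(T-xx^t).\tag{7.1}$$

In degrees one and two, every form of even weight and level one is a polynomial in Eisenstein series of level one. This fails in general.

**Theorem 7.1.** *Let $n\ge24$, and let $k>n+13$ be even. Then some form of weight $k$ and level one is not a polynomial in the level one Eisenstein series $E_j$.*

*Proof.* Let $2T_0$ be a Gram matrix of an indecomposable even unimodular lattice $L$ of rank $24$, and put $T=\mathrm{diag}(T_0,0)$.

Suppose that $T=T_1+T_2$ with $T_1,T_2\in\Lambda$ positive semidefinite. Then $L$ embeds isometrically in $L_1\perp L_2$, where $L_i$ is the positive definite lattice attached to $2T_i$. Being unimodular, $L$ is an orthogonal summand. By the uniqueness of the decomposition into indecomposable lattices [17, 105:1], it lies in $L_1$ or in $L_2$. So $T_1=0$ or $T_2=0$.

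The coefficient of $e_T$ in a polynomial in the $E_j$ is therefore a fixed linear combination of the coefficients of $e_T$ in the $E_j$ themselves. By Siegel's formula [23] these depend only on the genus of $L$, so they are the same for all such $L$.

Now let $\vartheta$ be the degree $n$ theta series of the Leech lattice. The coefficient of $e_T$ in $\vartheta E_{k-12}$ exceeds that in $E_{k-12}$ when $L$ is the Leech lattice, and equals it for every other such $L$. Hence $\vartheta E_{k-12}$ is not a polynomial in the $E_j$. ∎
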